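# The minimax rate for panel regression with interactive fixed effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of $\beta$ in the $N\times T$ panel regression $Y=\beta X+\Gamma+U$, where $\Gamma$ has rank at most $R$ and nothing is assumed about factor strength. We prove finite-sample minimax bounds for every regressor $X$ and all $N,T,R$. For Gaussian errors and fixed $R$, the rate is the reciprocal of the Frobenius distance from $X$ to the matrices of rank $2R$. For standard regressors the rate is $R/\sqrt{NT}$ under dependent sub-Gaussian errors and $R/(\log(eR)\sqrt{NT})$ under i.i.d. Gaussian errors. The best previous general rate was $1/\min(N,T)$, for fixed $R$. Staggered adoption designs also admit the root-$NT$ rate, exactly when there are more than $2R$ cohorts. However, no root-$NT$ $t$-statistic is uniformly asymptotically normal. We give instead a rate-optimal finite-sample confidence interval that needs no variance estimate.

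## 1. The problem and previous results

We observe $Y,X\in\mathbb R^{N\times T}$ with
$$Y=\beta X+\Gamma+U,\qquad \beta\in\mathbb R,\quad \operatorname{rank}\Gamma\le R,\quad R\ge1. \tag{1}$$
The regressor $X$ is fixed, or conditioned on. The matrix $\Gamma$ is otherwise unrestricted: it may depend on $X$, and its factors may have any strength. Zhu (2019) asked how well $\beta$ can be learned without strong factors. The best previous answers known to me are as follows.

* With strong factors, least squares is root-$NT$ consistent and asymptotically normal for comparable $N$ and $T$ (Bai 2009; Moon and Weidner 2015). Without them, its known rate is $(N\wedge T)^{-1/2}$.
* Zhu (2019) attains $(NT)^{-1/2}$ for fixed ranks in a special model. There $U$ is i.i.d. Gaussian, and $X$ is a low-rank matrix plus i.i.d. Gaussian noise independent of $\Gamma$. Zhu also shows that robust intervals cannot match the strong-factor variance.
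* Armstrong, Weidner and Zeleneev (2022, "AWZ") attain $1/(N\wedge T)$ for general high-rank regressors and dependent errors, with bias-aware intervals. Chetverikov and Manresa (2022) attain the same rate when $X$ has a factor structure.
* Higgins (2021) projects the model onto the column space of the regressors. Without strong factors he obtains the rate $\sqrt{T/N}$, which is parametric for fixed $T$.

These results leave open the optimal rate for unbalanced panels, for general designs and for growing $R$. They also leave open whether conservative inference, whose cost in power is studied by Freeman (2026), can be replaced by a $t$-test with a larger standard error.

## 2. Results

Let $s_1\ge s_2\ge\cdots$ be the singular values of $X$, with $s_j=0$ for $j>n:=\operatorname{rank}X$. Put
$$\tau_r=\Big(\sum_{j>r}s_j^2\Big)^{1/2},\qquad \omega_r=\max_{k>r}\sqrt k\,s_k,\qquad q=\lfloor R/2\rfloor .$$
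The letters $c,C$ denote positive universal constants, and $1/0=\infty$. The operator, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. We write $\langle A,B\rangle=\operatorname{tr}A^\top B$ and $\operatorname{sym}A=(A+A^\top)/2$. Eigenvalues $\lambda_j$ of symmetric matrices are in decreasing order.

Let $\mathcal R_G=\inf_{\hat\beta}\sup_{\beta,\Gamma}\mathbb E|\hat\beta-\beta|$ be the minimax risk when the entries of $U$ are i.i.d. $N(0,\sigma^2)$ with $\sigma$ known. Let $\mathcal R_S$ be the minimax risk when the supremum also runs over all error laws satisfying
$$\mathbb E e^{\langle B,U\rangle}\le e^{\sigma^2\|B\|_F^2/2}\quad\text{for all }B. \tag{S}$$
Condition (S) allows heteroskedasticity and both serial and cross-sectional dependence.

**Theorem 1 (Gaussian errors).** For all $N,T,R$ and $X$,
$$c\sigma\max\Big\{\frac1{\tau_{2R}},\ \frac{R}{\log(eR)\,\tau_q}\Big\}\le\mathcal R_G\le C\sigma\min\Big\{\frac R{\tau_{2R}},\ \frac{R}{\log(eR)\,\tau_{3R}}\Big\}.$$

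Thus for fixed $R$ the rate is $\sigma/\tau_{2R}$ for **every** design. The dependence on $R$ is sharp, including the logarithm, whenever $\tau_q\asymp\tau_{3R}$.

For dependent errors we use a closed-form estimator. Let $P_k,Q_k$ contain the first $k\le n$ left and right singular vectors of $X$, and let $S_k=\operatorname{diag}(s_1,\dots,s_k)$. Define
$$H=\operatorname{sym}\big(S_k^{-1/2}P_k^\top YQ_kS_k^{-1/2}\big),\qquad M_d(H)=\frac1{k-2d}\sum_{j=d+1}^{k-d}\lambda_j(H). \tag{2}$$
The *spectral trimmed mean* is $\hat\beta_{\rm tr}=M_R(H)$, where $k>2R$ attains $\omega_{2R}$. It uses neither $\sigma$ nor an estimate of the factors.

**Theorem 2 (dependent errors).** For all $N,T,R$ and $X$,
$$c\sigma R/\omega_q\le\mathcal R_S\le C\sigma R/\omega_{2R}.$$
If $n>2R$ and (S) holds, then for every $x>0$, with probability at least $1-4e^{-x}$,
$$|\hat\beta_{\rm tr}-\beta|\le C\sigma\,(R+\sqrt{Rx})/\omega_{2R}. \tag{3}$$

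The minimax bounds in both theorems also hold for the expected length of 95% confidence intervals. The two error classes differ even for $R=1$: if $s_j=j^{-1/2}$ for $j\le n$, then $\mathcal R_S\asymp\sigma$ but $\mathcal R_G\asymp\sigma/\sqrt{\log n}$.

### Two examples

*High-rank regressors.* Suppose $\|X\|_F\lesssim\sqrt{NT}$ and $\|X\|_*\gtrsim\sqrt{NT(N\wedge T)}$. This holds with high probability if $X=D+V$, where $D$ is any fixed matrix with $\|D\|_F\lesssim\sqrt{NT}$ and $V$ is standard Gaussian, because $\|X\|_*\ge\langle X,V\rangle/\|V\|$.

For $r$ below a small multiple of $N\wedge T$, we have $\sum_{j\le r}s_j\le\sqrt r\|X\|_F\le\|X\|_*/2$. Hence
$$\|X\|_*/2\le\sum_{j>r}s_j\le\sqrt{N\wedge T}\,\min(\tau_r,2\omega_r).$$
Since $\tau_r,\omega_r\le\|X\|_F$, both are of order $\sqrt{NT}$.

*Staggered adoption.* Let $X$ be the treatment indicator for $G$ equal cohorts adopting at equally spaced dates. That is, $X$ is the Kronecker product of the $G\times G$ triangular matrix of ones with an $(N/G)\times(T/G)$ matrix of ones. For $j\le G$,
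$$s_j=\frac{\sqrt{NT}}{2G\sin\frac{(2j-1)\pi}{4G+2}}\asymp\frac{\sqrt{NT}}j .$$
So $\omega_r\asymp\sqrt{NT/(r+1)}$ for $r<G$, and $\tau_r$ has the same order for $r\le3G/4$. The risk is infinite if $G\le2R$, and $\mathcal R_S\asymp\sigma R^{3/2}/\sqrt{NT}$ if $G>2R$.

The AWZ interval includes a bias allowance of order $R\|U\|\|A\|$, for weights with $\langle A,X\rangle=1$. Since $\|A\|\ge1/\|X\|_*$, its length is at least of order $\sigma R\sqrt{N\vee T}/\|X\|_*$, even under i.i.d. Gaussian errors. With $\sigma=1$ the orders compare as follows.

| Design | AWZ length, at least | $\mathcal R_S$ | $\mathcal R_G$ |
|---|---|---|---|
| High rank, $R/(N\wedge T)$ small | $\dfrac R{N\wedge T}$ | $\dfrac R{\sqrt{NT}}$ | $\dfrac R{\log(eR)\sqrt{NT}}$ |
| Staggered, $G\ge4R$ | $\dfrac R{\sqrt{N\wedge T}\,\log G}$ | $\dfrac{R^{3/2}}{\sqrt{NT}}$ | $\dfrac{R^{3/2}}{\log(eR)\sqrt{NT}}$ |

### Inference

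The parametric rate survives weak factors, but normal inference at that rate does not.

**Theorem 3 (no valid root-$NT$ $t$-statistic).** Let $0<h\le1/2$.

(a) In model (1) with i.i.d. $N(0,\sigma^2)$ errors and any $X\ne0$, put $\nu=\sigma/\|X\|_F$. Suppose a test of $\beta=0$ has level $\alpha$ for all $\Gamma$ of rank at most $R$. Then for every $\Gamma_0$ of rank less than $R$, its power at $(\beta,\Gamma)=(h\nu,\Gamma_0)$ is at most $\alpha+\sqrt2h^2$.

(b) Consider Zhu's model $X=D+V$, $Y=\beta X+\Gamma+U$. Here $D,\Gamma$ are nonrandom with rank at most one, and $V,U$ are independent with i.i.d. centered Gaussian entries of unknown variances in $[1/2,2]$. Put $\nu=(NT)^{-1/2}$. There is a parameter with $D=\Gamma=0$ and $\beta\ge h\nu/3$ at which every level-$\alpha$ test of $\beta=0$ has power at most $\alpha+\sqrt2h^2$.

(c) In either setting, there is no sequence of statistics $\hat\beta$ and $\widehat{\rm se}>0$ with both of these properties:

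* $(\hat\beta-\beta)/\widehat{\rm se}\Rightarrow N(0,1)$ along every parameter sequence;
* for some constant $M$, $\mathbb P(\widehat{\rm se}\le M\nu)\to1$ along every parameter sequence without factors.

Zhu (2019, §3.2) suggests, by analogy with the partially linear model, that the robust asymptotic variance is at least the ratio of the two noise variances. Theorem 3 shows that no finite variance is attainable by a uniformly asymptotically normal estimator.

Valid inference at the optimal rate is nevertheless possible without knowing the error covariance. Split the rows into $g_0$ groups, giving blocks $(Y_g,X_g,U_g)$ with $\operatorname{rank}X_g>4R$. In group $g$, form $H_g$ as in (2) with $k$ attaining $\omega_{4R}(X_g)$, and set
$$\hat\beta_g^{\pm}=\frac1{k-4R}\sum_{j=2R+1}^{k-2R}\lambda_{j\mp R}(H_g).$$

**Theorem 4 (a finite-sample interval).** Suppose the $U_g$ are independent and each has the same law as its negative. Then $[\min_g\hat\beta_g^-,\ \max_g\hat\beta_g^+]$ covers $\beta$ with probability at least $1-2^{1-g_0}$. Under (S), its expected length is at most $C\sigma R\sum_g1/\omega_{4R}(X_g)$.

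Six groups give coverage above 96%. The length is then of order $\mathcal R_S$ in both examples, provided each group has a design of the same type.

Control variables can also be included. Let $Y=X(\beta)+\Gamma+U$, where $X(v)=\sum_{l=1}^pv_lX_l$ with linearly independent $X_l$.

**Theorem 5 (several regressors).** Assume (S), and suppose $\|X(v)\|_F\le\kappa\,\omega_{2R}(X(v))$ for all $v$. There is an estimator such that for every $x>0$, with probability at least $1-4e^{-x}$,
$$\|X(\hat\beta-\beta)\|_F\le C\kappa\sigma\Big(R+\sqrt{R\,(x+p\log(e\kappa R))}\Big).$$

## 3. The trimmed mean

The starting point is that $R$ factors, however strong, move the ordered spectrum by at most $R$ positions. In this respect they behave like $R$ outliers.

**Lemma 1.** Let $A$ be symmetric $k\times k$, and let $\Delta=\operatorname{sym}\Gamma_1$ with $\operatorname{rank}\Gamma_1\le R$. For $j\le k-R$,
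$$\lambda_{j+R}(A)\le\lambda_j(A+\Delta),\qquad\lambda_{j+R}(A+\Delta)\le\lambda_j(A).$$
Consequently $|\operatorname{tr}\psi(A+\Delta)-\operatorname{tr}\psi(A)|\le2R$ for every nondecreasing $\psi:\mathbb R\to[-1,1]$.

*Proof.* The quadratic form of $\Delta$ vanishes on $\ker\Gamma_1$. This kernel meets the span of the top $j+R$ eigenvectors of $A$ in dimension at least $j$. The Courant–Fischer theorem gives the first inequality, and exchanging $A$ and $A+\Delta$ gives the second. Summing over $j\le k-R$ leaves $R$ unmatched terms in each trace. ∎

**Proof of the upper bound in Theorem 2.** The matrix in (2) is $H=\beta I+\Delta+E$, where $\Delta$ is as in Lemma 1 and
$$E=\operatorname{sym}(S_k^{-1/2}P_k^\top UQ_kS_k^{-1/2}).$$
By Lemma 1, $M_R(H)-\beta$ lies between the average of the lowest $k-2R$ eigenvalues of $E$ and the average of the highest $k-2R$. The average of any $k-d$ eigenvalues of $E$ is within $2d\|E\|/k$ of $\operatorname{tr}E/k$. Hence, deterministically,
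$$|\hat\beta_{\rm tr}-\beta|\le\frac{|\operatorname{tr}E|+4R\|E\|}k. \tag{4}$$

Under (S), $\operatorname{tr}E=\langle P_kS_k^{-1}Q_k^\top,U\rangle$ is sub-Gaussian with parameter $\sigma\sqrt k/s_k$. For a unit vector $v$, the variable $v^\top Ev$ is sub-Gaussian with parameter $\sigma/s_k$. Also $\|E\|\le2\max|v^\top Ev|$ over a $1/4$-net of the sphere with at most $9^k$ points. So, with probability at least $1-4e^{-x}$,
$$|\operatorname{tr}E|\le\frac{\sigma\sqrt{2kx}}{s_k},\qquad\|E\|\le\frac{2\sigma\sqrt{2(k\log9+x)}}{s_k}. \tag{5}$$
Substituting in (4) and using $k>2R$ gives (3). Integrating the tail gives the risk bound. ∎

By (4), the rate needs only $\operatorname{tr}E=O_P(\sigma\sqrt k/s_k)$ and $\|P_k^\top UQ_k\|=O_P(\sigma\sqrt k)$. The gain over AWZ comes from replacing $\|U\|$ by the norm of this $k\times k$ compression. The compression is a truncated, two-sided version of Higgins's projection.

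**Proof of Theorem 4.** Lemma 1 gives
$$\hat\beta_g^-\le\beta+M_{2R}(E_g)\le\hat\beta_g^+ .$$
Since $M_{2R}$ is an odd function, the variables $M_{2R}(E_g)$ are independent and symmetric. The interval can miss $\beta$ only if all are positive or all are negative, which has probability at most $2^{1-g_0}$. This last step is the convex-hull argument of Kuchibhotla, Balakrishnan and Wasserman (2024).

By Lemma 1 again, both $\hat\beta_g^\pm-\beta$ lie between the averages of the lowest and of the highest $k-4R$ eigenvalues of $E_g$. So they satisfy (4) with $8R$ in place of $4R$. Apply (5) and sum over $g$. ∎

**Proof of Theorem 5.** Give $\mathbb R^p$ the norm $\|X(v)\|_F$. Let $\mathcal V$ be an $\eta$-net of its unit sphere, with $\eta=1/(2\kappa\sqrt{3R})$ and $|\mathcal V|\le(3/\eta)^p$.

For $v\in\mathcal V$ put $w_v=\omega_{2R}(X(v))\ge1/\kappa$. Let $F_v(A)$ be $w_v$ times the spectral trimmed mean for outcome $A$ and regressor $X(v)$. Then $F_v(A+tX(v))=F_v(A)+tw_v$. By the Hoffman–Wielandt inequality, $F_v$ is Lipschitz in Frobenius norm with constant $\sqrt{k/(k-2R)}\le\sqrt{3R}$.

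Put $\Psi(b)=\max_{v\in\mathcal V}|F_v(Y-X(b))|$. Approximating the direction of $\beta-b$ by a point of $\mathcal V$ gives
$$\Psi(b)\ge\|X(\beta-b)\|_F/(2\kappa)-\Psi(\beta).$$
So $\Psi$ has a minimizer $\hat\beta$, and $\|X(\hat\beta-\beta)\|_F\le4\kappa\Psi(\beta)$. Bound $\Psi(\beta)$ by (3) and a union bound over $\mathcal V$. ∎

## 4. The upper bound in Theorem 1

**Reduction.** Scale so that $\sigma=1$. Replacing $Y$ by $P_n^\top YQ_n$ gives model (1) with $X=S:=S_n$ and the same error class. Conversely, any construction in this $n\times n$ model embeds in the original one through $A\mapsto P_nAQ_n^\top$. In the Gaussian case the remaining coordinates are independent pure noise. So in Sections 4 and 5 we take $X=S$.

### 4.1 A dimension-free bound for spectral statistics

Define the entire function
$$\psi(x)=\frac2\pi\int_0^1(1-t)\frac{\sin tx}t\,dt .$$
It is odd, and $\psi'(x)=2(1-\cos x)/(\pi x^2)$. So on the real line it increases from $-1$ to $1$, and $\psi'(0)>0$. Hence there is a universal $a>0$ with
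$$\psi(x)\ge0.9\min(1,x/a)\qquad(x\ge0). \tag{6}$$

The next lemma is the main tool. Its bound depends on neither the dimension nor the size of $A$. The noise in it is deliberately not symmetric.

**Lemma 2.** Let $A$ be real symmetric. Let $W$ be diagonal and nonnegative with $\|W\|_F\le\epsilon$, and let $U$ have independent centered entries of variance one. Put $\hat A=A+W^{1/2}UW^{1/2}$. With probability at least $1-2\epsilon^2$, for all $K>0$,
$$|\operatorname{tr}\psi(K\hat A)-\operatorname{tr}\psi(KA)|\le\tfrac12\sqrt{e^{4K}-1}.$$

*Proof.* We may assume $\epsilon^2\le1/2$. For $\operatorname{Im}z>0$, put $F(z)=W^{1/2}(z-A)^{-1}W^{1/2}$ and
$$D(z)=\frac{\det(z-\hat A)}{\det(z-A)}=\det(I-F(z)U).$$

*Step 1: the second moment of $D$.* By the Cauchy–Binet formula,
$$D-1=\sum_{d\ge1}(-1)^d\sum_{|I|=|J|=d}\det F_{IJ}\,\det U_{JI}.$$
Distinct square-free monomials in the entries of $U$ are orthonormal. So the minors of $U$ are orthogonal, and those of order $d$ have second moment $d!$. The sum $\sum_{I,J}|\det F_{IJ}|^2$ is the $d$th elementary symmetric function of the eigenvalues of $FF^*$, and is therefore at most $\|F\|_F^{2d}/d!$. Thus
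$$\mathbb E|D(z)-1|^2\le\sum_{d\ge1}\|F(z)\|_F^{2d}. \tag{7}$$

*Step 2: integration along a line.* For any complex matrix $B$,
$$\|W^{1/2}BW^{1/2}\|_F^2\le\sum_{i,j}\frac{w_i^2+w_j^2}2|B_{ij}|^2\le\epsilon^2\|B\|^2 .$$
So $\|F(x+i)\|_F\le\epsilon$ for real $x$, and on this line the right side of (7) is at most $2\|F\|_F^2$. Since $(z-A)^{-1}=-i\int_0^\infty e^{izt}e^{-itA}dt$, Plancherel's theorem gives
$$\int_{\mathbb R}\|F(x+i)\|_F^2\,dx=2\pi\int_0^\infty e^{-2t}\|W^{1/2}e^{-itA}W^{1/2}\|_F^2\,dt\le\pi\epsilon^2 .$$
Hence $\mathcal J=\int|D(x+i)-1|^2dx$ has mean at most $2\pi\epsilon^2$. From now on we work on the event $\mathcal J\le\pi$, which has probability at least $1-2\epsilon^2$.

*Step 3: taking logarithms.* The function $D-1$ is rational, vanishes at infinity and has only real poles. By partial fractions, $D(z)-1=\int_0^\infty e^{izt}f(t)\,dt$ for some $f$ of polynomial growth. Plancherel's theorem gives $\int_0^\infty e^{-2t}|f|^2dt=\mathcal J/(2\pi)\le1/2$.

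By Cauchy–Schwarz, $|D(z)-1|\le1/2$ when $\operatorname{Im}z\ge2$. In this half-plane, therefore, $\hat A$ has no eigenvalue, the principal logarithm of $D$ is analytic, and $|\log D|\le2|D-1|$. It follows that
$$\int_{\mathbb R}|\log D(x+2i)|^2dx\le8\pi\int_0^\infty e^{-4t}|f|^2dt\le4\pi .$$

Let $g(t)=\operatorname{tr}e^{-it\hat A}-\operatorname{tr}e^{-itA}$, so that $g(0)=0$. For $\operatorname{Im}z\ge2$,
$$\log D(z)=-\int_0^\infty e^{izt}\frac{g(t)}t\,dt .$$
Indeed, both sides have derivative $\operatorname{tr}(z-\hat A)^{-1}-\operatorname{tr}(z-A)^{-1}$ and vanish at $i\infty$. Plancherel's theorem now gives $\int_0^\infty e^{-4t}|g(t)|^2t^{-2}dt\le2$.

*Step 4: conclusion.* We have $\psi(Kx)=\frac2\pi\int_0^K(1-t/K)\,t^{-1}\sin(tx)\,dt$. Since both matrices are real, $\operatorname{tr}\sin(t\hat A)-\operatorname{tr}\sin(tA)=-\operatorname{Im}g(t)$. By Cauchy–Schwarz, the quantity to be bounded is at most
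$$\frac2\pi\int_0^K\frac{|g(t)|}t\,dt\le\frac{\sqrt2}\pi\sqrt{e^{4K}-1}.\qquad∎$$

Step 1 adapts the determinant expansion of Bordenave, Chafaï and García-Zelada (2022). Step 4 is a Cauchy deconvolution, as in free deconvolution (Tarrago 2020).

### 4.2 A test for the sign of $\beta-b$

Assume $\tau_{3R}>0$. Draw an independent standard Gaussian matrix $\Xi$ and set
$$\tilde Y=\operatorname{sym}Y+(\Xi-\Xi^\top)/2=\beta S+\operatorname{sym}\Gamma+\tilde U .$$
The symmetric and skew parts of a standard Gaussian matrix are independent, so $\tilde U$ is standard Gaussian. The mean of $\tilde Y$ is now symmetric. This noise injection appears in Cheng, Wei and Chen (2020, Appendix G).

Put $\bar s_j=\min(s_j,s_{3R})$, $\bar\tau^2=\sum_j\bar s_j^2$ and $p_j=\bar s_j^2/\bar\tau^2$. Then $\bar\tau\ge\tau_{3R}$, $\sum_jp_j=1$ and $p_j\le1/(3R)$. Let
$$K=\tfrac14\log(1+R^2),\qquad r=\frac{3aR}{K\bar\tau}\le\frac{CR}{\log(eR)\,\tau_{3R}} .$$
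For $b\in\mathbb R$ and $\rho>0$, define
$$W=\frac r{\rho\bar\tau}\operatorname{diag}(\bar s_j^2/s_j),\qquad \mathcal T(b,\rho)=\operatorname{tr}\psi\big(KW^{1/2}(\tilde Y-bS)W^{1/2}\big).$$
Note that $\|W\|_F\le r/\rho$. The matrix inside $\psi$ has mean
$$KA=\frac{\beta-b}\rho\,3aR\operatorname{diag}(p_j)+\Delta,$$
with $\Delta$ as in Lemma 1. If $\beta-b\ge\rho$, then Lemma 1 and (6) give
$$\operatorname{tr}\psi(KA)\ge0.9\sum_j\min(1,3Rp_j)-2R=0.7R .$$
Likewise $\operatorname{tr}\psi(KA)\le-0.7R$ if $\beta-b\le-\rho$. For our choice of $K$, the error bound in Lemma 2 is $R/2$. Hence
$$\mathbb P\big(\operatorname{sign}\mathcal T(b,\rho)\ne\operatorname{sign}(\beta-b)\big)\le2r^2/\rho^2\quad\text{whenever }|\beta-b|\ge\rho. \tag{8}$$

### 4.3 From tests to an estimator

Let $\rho_\ell=2^\ell r$ and start from $b_L=\hat\beta_{\rm tr}$. For $\ell=L-1,\dots,0$, let $b_\ell$ be the smallest $b\in\rho_\ell\mathbb Z$ with $|b-b_{\ell+1}|\le6\rho_\ell$ and $\mathcal T(b,\rho_\ell)<0$. If there is none, set $b_\ell=b_{\ell+1}$. In all cases $|b_0-b_\ell|\le6\rho_\ell$.

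Let $\mathcal F_\ell$ be the event that $\mathcal T(b,\rho_\ell)$ has the wrong sign at some $b\in\rho_\ell\mathbb Z$ with $\rho_\ell\le|b-\beta|\le10\rho_\ell$. There are at most 21 such points, and they are nonrandom. So (8) gives $\mathbb P(\mathcal F_\ell)\le42\cdot4^{-\ell}$.

Suppose $|b_{\ell+1}-\beta|\le2\rho_{\ell+1}$. Then the search window lies within $10\rho_\ell$ of $\beta$, and it contains a grid point in $[\beta+\rho_\ell,\beta+2\rho_\ell]$. Outside $\mathcal F_\ell$, it follows that $|b_\ell-\beta|\le2\rho_\ell$. This leaves three cases.

* If $|b_L-\beta|\le2\rho_L$ and no $\mathcal F_\ell$ occurs, then $|b_0-\beta|\le2r$.
* If $|b_L-\beta|\le2\rho_L$ and $\ell$ is the largest index for which $\mathcal F_\ell$ occurs, then $|b_0-\beta|\le8\rho_{\ell+1}=16\rho_\ell$.
* If $|b_L-\beta|>2\rho_L$, then $|b_0-\beta|\le4|b_L-\beta|\le2(b_L-\beta)^2/\rho_L$.

Therefore
$$\mathbb E|b_0-\beta|\le2r+672\,r\sum_{\ell\ge0}2^{-\ell}+2\,\mathbb E(\hat\beta_{\rm tr}-\beta)^2/\rho_L .$$
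By (3), the last term is at most $r$ for a large $L$ depending only on $X$ and $R$. Averaging over $\Xi$ removes the randomization without increasing the risk. Thus $\mathcal R_G\le CR/(\log(eR)\tau_{3R})$.

Finally, $\tau_{2R}^2\le Rs_{2R+1}^2+\tau_{3R}^2\le\omega_{2R}^2+\tau_{3R}^2$. Combining the bound just proved with $\mathcal R_G\le CR/\omega_{2R}$ gives $\mathcal R_G\le CR/\tau_{2R}$. ∎

## 5. Lower bounds

We use a standard form of Le Cam's method. TV denotes total variation distance.

**Lemma 3.** Suppose two priors give laws of $Y$ at distance $\mathrm{TV}\le1/4$. Suppose $\beta\le b$ under the first and $\beta\ge b+\delta$ under the second, each with probability at least $0.95$. Then the minimax risk is at least $\delta/7$, and every 95% interval has worst-case expected length at least $\delta/2$.

*Proof.* The test $\hat\beta>b+\delta/2$ has error probabilities summing to at least $3/4$. So the two probabilities of $|\hat\beta-\beta|\ge\delta/2$ sum to at least $0.65$, which gives the first claim.

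Under the first prior, a 95% interval meets $(-\infty,b]$ with probability at least $0.9$, and meets $[b+\delta,\infty)$ with probability at least $0.9-0.25$. So its length is at least $\delta$ with probability at least $0.55$. ∎

### 5.1 The bound $1/\tau_{2R}$

Write $S=S^{(1)}+S^{(2)}+S^{(3)}$, keeping respectively the first $R$, the next $R$ and the remaining diagonal entries. The parameters $(0,\delta S^{(1)})$ and $(\delta,-\delta S^{(2)})$ give means that differ by $\delta S^{(3)}$. By Pinsker's inequality, $\mathrm{TV}\le\delta\tau_{2R}/2$.

Lemma 3 gives $\mathcal R_G\ge c/\tau_{2R}$. If $\tau_{2R}=0$, then $\delta$ is arbitrary and both risks are infinite. In the rest of this section we assume $\tau_{2R}>0$ and put $m=R-q=\lceil R/2\rceil$.

### 5.2 The bound $R/(\log(eR)\tau_q)$

**One factor that imitates the regressor.** Let $t_j\ge0$ with $\sum_jt_j^2=1$. Let $u_j=\sqrt{t_j}\,\varepsilon_j$ for independent random signs $\varepsilon_j$, and put
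$$Z=uu^\top-\operatorname{diag}(t).$$
For a law $\mu$ on $[-1/2,1/2]$ with moments $\mu_k$, let $P_\mu$ be the law of $\theta Z+U$. Here $\theta\sim\mu$, $Z$ and the standard Gaussian matrix $U$ are independent.

**Lemma 4.** $\displaystyle 4\,\mathrm{TV}(P_\mu,P_{\mu'})^2\le\sum_{k\ge2}2^k(\mu_k-\mu'_k)^2$.

*Proof.* For a random matrix $A$ independent of $U$, let $L_A$ be the density of $A+U$ with respect to the law of $U$. For independent $A$ and $A'$, the Gaussian moment generating function gives
$$\mathbb E\,L_A(U)L_{A'}(U)=\mathbb E\,e^{\langle A,A'\rangle}. \tag{9}$$
The quantity $4\,\mathrm{TV}^2$ is at most the squared $L^2$ distance between the two densities. By (9), this distance equals
$$\sum_{k\ge1}(\mu_k-\mu'_k)^2\,\frac{\mathbb E\langle Z,Z'\rangle^k}{k!},$$
where $Z'$ is an independent copy of $Z$. Now $\langle Z,Z'\rangle=\xi^2-1$ with $\xi=\sum_jt_j\varepsilon_j\varepsilon_j'$, so the term $k=1$ vanishes. Khintchine's inequality gives $\mathbb E\xi^{2k}\le(2k-1)!!$. Hence $\mathbb E|\xi^2-1|^k\le(2k-1)!!+1\le2^kk!$. ∎

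The first moment does not appear in Lemma 4. We now match the next moments, following Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011).

**Moment matching.** Let $d=\lceil2\log_2(4m)\rceil$. Bernstein's inequality states that $|p'(0)|\le d\max_{[-1,1]}|p|$ for polynomials of degree at most $d$. By the Hahn–Banach and Riesz theorems, there is a signed measure $\zeta$ on $[-1,1]$ of total variation norm at most $d$ such that $\int p\,d\zeta=p'(0)$ for these polynomials.

Taking $p=1$ shows that $\zeta_+$ and $\zeta_-$ have equal mass, at most $d/2$. Complete $2\zeta_\pm/d$ to probability measures by adding the same atom at zero, and rescale to $[-1/2,1/2]$. This gives laws $\mu,\mu'$ with
$$\mu_1-\mu'_1=1/d,\qquad\mu_k=\mu'_k\quad(2\le k\le d).$$
Since $|\mu_k-\mu_k'|\le2^{1-k}$, Lemma 4 gives $\mathrm{TV}(P_\mu,P_{\mu'})\le2^{-d/2}\le1/(4m)$.

**The priors.** Take $t_j=s_j\mathbf 1\{j>q\}/\tau_q$, and let $S_{\le q}$ keep the first $q$ diagonal entries of $S$. Draw independent copies $u^{(1)},\dots,u^{(m)}$ of $u$. Draw $\theta_1,\dots,\theta_m$ independently, from $\mu$ for one prior and from $\mu'$ for the other. Set
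$$\beta=-\frac1{\tau_q}\sum_{i=1}^m\theta_i,\qquad\Gamma=\sum_{i=1}^m\theta_iu^{(i)}u^{(i)\top}-\beta S_{\le q}.$$
Then $\operatorname{rank}\Gamma\le m+q=R$, and $Y=\sum_i\theta_iZ^{(i)}+U$.

Change the laws of the $\theta_i$ one at a time. Adding an independent matrix cannot increase TV, so each change costs at most $1/(4m)$. The two laws of $Y$ are therefore within $1/4$.

The two prior means of $\tau_q\beta$ differ by $m/d$, and each variance is at most $m/4$. By Chebyshev's inequality, $\tau_q\beta$ is within $m/(4d)$ of its mean with probability at least $1-4d^2/m$. This exceeds $0.95$ once $R$ exceeds a universal constant. Lemma 3 then applies with $\delta=m/(2d\tau_q)$.

For smaller $R$, Section 5.1 suffices, because $\tau_{2R}\le\tau_q$. This completes the proof of Theorem 1. ∎

### 5.3 The lower bound in Theorem 2

We construct a random matrix of rank at most $m$ with mean $S_{>q}=S-S_{\le q}$, whose fluctuations are sub-Gaussian with parameter $C\omega_q/m$.

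We use concentration on the special orthogonal group (Meckes 2019, Chapter 5) in the following form. Let $O$ be uniform on the $d\times m$ matrices with orthonormal columns, where $d\ge4m$. If $f$ is $L$-Lipschitz in Frobenius norm, then
$$\mathbb Ee^{f(O)-\mathbb Ef(O)}\le e^{CL^2/d}. \tag{10}$$

Partition the indices $j>q$ into consecutive blocks $I_0,I_1,\dots$ of sizes $d_\ell=2^{\ell+2}m$. Pad the last block with zero singular values. The corresponding rows below vanish and can be deleted. Since $q+1\ge m$, every $j\in I_\ell$ satisfies $j\ge d_\ell/4$, and so $s_j\le2\omega_q/\sqrt{d_\ell}$.

Take independent uniform matrices $O_\ell$ of size $d_\ell\times m$, and let $A$ stack the blocks
$$A_\ell=\sqrt{d_\ell/m}\ \operatorname{diag}(\sqrt{s_j}:j\in I_\ell)\,O_\ell$$
below $q$ zero rows. Since $\mathbb EO_\ell=0$ and $\mathbb EO_\ell O_\ell^\top=(m/d_\ell)I$, we have $\mathbb EAA^\top=S_{>q}$.

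Put $a_\ell=2\omega_q\sqrt{d_\ell}/m$. Then $\|A_\ell\|^2\le a_\ell$, and the map $O_\ell\mapsto A_\ell$ is $\sqrt{a_\ell}$-Lipschitz. The stack $A_{<\ell}$ of earlier blocks satisfies $\|A_{<\ell}\|^2\le\sum_{i<\ell}a_i\le4a_\ell$.

For symmetric $B$, write $\langle B,AA^\top\rangle=\sum_\ell f_\ell$, where
$$f_\ell=\langle B_{\ell\ell},A_\ell A_\ell^\top\rangle+2\langle B_{\ell,<\ell},A_\ell A_{<\ell}^\top\rangle .$$
Given the earlier blocks, $f_\ell$ has the nonrandom mean $\sum_{j\in I_\ell}B_{jj}s_j$. It is Lipschitz in $O_\ell$ with constant $2a_\ell\|B_{\ell\ell}\|_F+4a_\ell\|B_{\ell,<\ell}\|_F$. The ratio $a_\ell^2/d_\ell=4\omega_q^2/m^2$ does not depend on $\ell$. Applying (10) conditionally, from the last block to the first, gives
$$\mathbb E\exp\langle B,AA^\top-S_{>q}\rangle\le\exp\big(C\omega_q^2\|B\|_F^2/m^2\big).$$
The same bound holds for general $B$, on replacing it by $\operatorname{sym}B$.

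So $U^*=\delta(AA^\top-S_{>q})$ satisfies (S) for $\delta=cm/\omega_q$. The random matrix $Y=\delta(S_{\le q}+AA^\top)$ has rank at most $R$, and it arises from model (1) in two ways:

* with $\beta=0$, a random $\Gamma=Y$, and $U=0$;
* with $\beta=\delta$, $\Gamma=0$, and $U=U^*$.

Lemma 3 gives $\mathcal R_S\ge cR/\omega_q$. ∎

## 6. Proof of Theorem 3

**(a)** Scale so that $\sigma=1$, and take $t_j=s_j/\|X\|_F$ in Section 5.2. Under the null, use the random parameter $\Gamma=\Gamma_0+hP_nuu^\top Q_n^\top$, which has rank at most $R$. Then
$$Y=h\nu X+\Gamma_0+hP_nZQ_n^\top+U .$$
The alternative is the same expression without the $Z$ term. Lemma 4, applied to the point masses at $h$ and $0$, gives
$$4\,\mathrm{TV}^2\le\sum_{k\ge2}(2h^2)^k\le8h^4 .$$
So the power is at most $\alpha+\sqrt2h^2$.

**(b)** Put $t=h\nu$. Let $A=vw^\top$, where $v\in\mathbb R^N$ and $w\in\mathbb R^T$ have independent random signs as entries. Under the null, take unit variances and the prior $D=\Gamma=\sqrt{t/2}\,A$.

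Under the alternative, take $D=\Gamma=0$ and
$$\beta=\frac t{2+t},\qquad\operatorname{Var}V_{ij}=1+\frac t2,\qquad\operatorname{Var}U_{ij}=\frac{1+t}{1+t/2}.$$
Then $X_{ij}$ and $Y_{ij}$ have variance $1+t/2$ and covariance $t/2$.

In both cases $(X-Y)/\sqrt2$ is standard Gaussian and independent of $(X+Y)/\sqrt2$. The latter is distributed as $\sqrt tA+\Xi$ under the null and as $\sqrt t\,\Xi'+\Xi$ under the alternative, where $\Xi,\Xi'$ are independent standard Gaussian matrices. By (9),
$$4\,\mathrm{TV}^2\le\sum_{k\ge1}\frac{t^k}{k!}\big\|\mathbb EA^{\otimes k}-\mathbb E\Xi^{\otimes k}\big\|_F^2 .$$
The odd terms vanish by symmetry. The term $k=2$ vanishes because $A$ and $\Xi$ have the same covariance. For even $k$, Khintchine's and Jensen's inequalities show that both
$$\|\mathbb EA^{\otimes k}\|_F^2=\mathbb E(v^\top v')^k\,\mathbb E(w^\top w')^k\quad\text{and}\quad\|\mathbb E\Xi^{\otimes k}\|_F^2=(k-1)!!\ \mathbb E\|\Xi\|_F^k$$
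are at most $((k-1)!!)^2(NT)^{k/2}\le k!\,(NT)^{k/2}$. Here $v',w'$ are independent copies of $v,w$. These bounds also justify the series expansion. Hence
$$4\,\mathrm{TV}^2\le4\sum_{k\ge4,\ k\text{ even}}h^k\le8h^4 .$$

**(c)** If such statistics existed, the test that rejects when $\hat\beta>0$ would have level $1/2+o(1)$. Consider the alternatives without factors in (a) or (b), where $\beta\ge h\nu/3$. There the test would have power at least $\Phi(h/(3M))-o(1)$, where $\Phi$ is the standard normal distribution function. So $\Phi(h/(3M))\le1/2+\sqrt2h^2$ for all $h\in(0,1/2]$. This is false for small $h$. ∎

## 7. Limitations

When $R$ grows and $\tau_q\gg\tau_{3R}$, the bounds of Theorem 1 can differ, by a factor of at most $CR$. Theorem 2 is sharp when $\omega_q\asymp\omega_{2R}$, and its lower bound uses dependent non-Gaussian errors. The lower bounds in both theorems let $\Gamma$ depend on $X$, as the fixed-effects model allows. The logarithmic gain is proved only for i.i.d. Gaussian errors of known variance. All results assume a constant coefficient and strictly exogenous regressors, so lagged outcomes are not covered.
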